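\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\Gamma}
\newcommand{\Zh}{\mathbb{Z}[\tfrac12]}
\newcommand{\rt}{\rho^{(2)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Corollary~\ref{cor:undecidable}}
\newtheorem*{introB}{Corollary~\ref{cor:invariants}}
\newtheorem*{introC}{Theorem~\ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Homology Cobordism of 3-Manifolds and Hilbert's Tenth Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for each odd prime $p$, no algorithm decides whether two closed $3$-manifolds are topologically $\Z_p$-homology cobordant. The same holds for rational homology cobordism. In fact one of the two manifolds may be any fixed closed oriented $3$-manifold with positive first Betti number, and the other may be taken to be hyperbolic. Hence no computable sequence of invariants, such as those that come from the derived $p$-series, classifies $3$-manifolds under these relations. Similarly, no algorithm decides whether a knot in a rational homology sphere is topologically rationally slice.
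\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Since J. Stallings' paper of 1965 \cite{St}, homology cobordism of $3$-manifolds has been studied by means of series of subgroups of the fundamental group. T. Cochran and S. Harvey showed that the finite quotients of $\pi_1$ by the terms of its derived $p$-series are invariants of $\Z_p$-homology cobordism \cite{CH}. Finer invariants are given by signatures and Witt classes attached to iterated $p$-covers and to infinite solvable covers \cite{COT,Ha,Ch2,CO}. Behind this work lies the question of whether such invariants can add up to an effective classification. In this paper we show that, in the topological category and for $p$ odd, they cannot.

Our manifolds are compact and oriented, $3$-manifolds are presented by triangulations, and \textbf{cobordisms are topological}. We write $\Z_p$ for the integers modulo $p$. Recall that an \textbf{$R$-homology cobordism} from $Y$ to $M$ is a $4$-manifold $W$ with
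$$
\partial W=M\sqcup -Y,\qquad H_*(W,Y;R)=H_*(W,M;R)=0 .
$$
A $\Zh$-homology cobordism is a $\Z_p$-homology cobordism for each odd $p$, and a $\Z_p$-homology cobordism is a $\Q$-homology cobordism. Our first result is:

\begin{introA}
Let $R$ be $\Z_p$ with $p$ an odd prime, or $\Q$, or $\Zh$. Let $Y$ be any closed connected $3$-manifold with $b_1(Y)>0$. No algorithm decides whether a closed $3$-manifold is $R$-homology cobordant to $Y$. This remains true if the input is required to be hyperbolic.
\end{introA}

For example, one cannot decide whether a $3$-manifold bounds a rational homology $S^1\times B^3$. By contrast, homeomorphism of $3$-manifolds is decidable \cite{Ku}. The closest earlier result known to us is the NP-hardness of the $4$-ball Euler characteristic of links \cite{MRST}. We know of no earlier undecidability theorem for these cobordism relations.

\begin{introB}
Let $R$ and $Y$ be as above. Let $I_1,I_2,\dots$ be invariants of $R$-homology cobordism such that, given $n$ and $M$, one can decide whether $I_n(M)=I_n(Y)$. Then there is a $3$-manifold $M$ that is not $R$-homology cobordant to $Y$, although $I_n(M)=I_n(Y)$ for all $n$.
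\end{introB}

Both statements follow from the negative solution of Hilbert's tenth problem \cite{Mat} and our main theorem:

\begin{introC}
Let $Y$ be a closed connected $3$-manifold with $b_1(Y)>0$. There is an algorithm that assigns to each integer polynomial $f$, in any number of variables, a closed connected $3$-manifold $M_f$ with the following properties.
\begin{itemize}
\item[a)] If $f$ has an integer zero then $M_f$ is $\Zh$-homology cobordant to $Y$.
\item[b)] If $M_f$ is $\Q$-homology cobordant to $Y$ then $f$ has an integer zero.
\end{itemize}
\end{introC}

The unknowns come from Klein bottles. The double of the orientable $I$-bundle over the Klein bottle bounds a $\Zh$-homology circle in infinitely many ways, which differ by Dehn twists. In the $y$-th of these a fixed loop $w$ becomes the $y$-th power of another fixed loop $a$. Thus a cobordism chooses an integer. Other pieces copy such integers, raise $2$ to their power, and test divisibility. The equation $f=0$ is in this way expressed by saying that certain loops die in the cobordism, and this is enforced by tying knots along the loops.

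The main difficulty is to exclude cobordisms in which $a$ itself dies, since there every relation holds for a trivial reason. We exclude them by means of characters of $2$-power order, even though a rational homology cobordism may have an arbitrary amount of $2$-torsion. This is Proposition~\ref{prop:survive}.

Several ingredients are borrowed. Forcing a loop to die by playing a large knot signature against the Cheeger--Gromov bound is due to Cochran and Teichner \cite{CT}; see also \cite{CHL}. That tying knots along null-homotopic loops is topologically harmless was shown for slice links by Cochran, Friedl and Teichner \cite{CFT}. Our duality arguments start from the higher-order Blanchfield pairings of \cite{COT}. The estimate for finite covers follows Casson and Gordon \cite{CG}, and is of the same kind as the rank inequality for $p$-covers in \cite{CH}. The determinant in Lemma~\ref{lem:det} is familiar from proofs of the principal ideal theorem \cite{Mag}.

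Our methods do not settle the cases $R=\Z$ and $R=\Z_2$, the case $b_1(Y)=0$, or the smooth category. In Section~\ref{sec:appl} we give an application to knot concordance.

\section{Basics}\label{sec:basics}

Here we gather one fact from arithmetic and two about satellites. All three are variations on known arguments.

\begin{defn}\label{defn:system}
A \textbf{divisibility system} has unknowns $y_1,\dots,y_l\in\Z$ and $e_1,\dots,e_k\in\Z_{\ge0}$. A \textbf{form} is an integer linear combination of $1$, the $y_j$, the $2^{e_i}$ and the $4^{e_i}$. The system is a finite list of conditions $L=0$ and $L\mid L'$ on forms, where each divisor $L$ is a form that never takes the value $0$.
\end{defn}

Without the powers, such systems are decidable \cite{Bel,Li}. For undecidability results in the spirit of the next lemma see \cite{De,Ph}.

\begin{lem}\label{lem:arith}
From $f$ one can compute a divisibility system that has a solution if and only if $f$ has an integer zero.
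\end{lem}

\begin{proof}
Since $2xx'=(x+x')^2-x^2-x'^2$, the equation $f=0$ can be replaced by linear equations and equations $z=x^2$ in further unknowns. For each of the latter take new unknowns $y,y',e$, put $n=3y+1$ and $m=6y'+3$, and replace $z=x^2$ by
\begin{gather*}
3x+1\mid n,\qquad 3x+2\mid n,\qquad 3z+1\mid n,\qquad 16n\mid m-1,\\
m\mid 2^e-(3x+1),\qquad m\mid 4^e-(9z+6x+1).
\end{gather*}
None of the divisors can vanish. If $z=x^2$, take $n=\pm(3x+1)(3x+2)(3z+1)$, and let $m>1$ be a power of $3$ that is congruent to $1$ modulo $16n$. Then $e$ exists because $2$ is a primitive root modulo every power of $3$.

Conversely, the conditions give $m\mid 9(x^2-z)$. They also give
$$
|n|\ge|(3x+1)(3x+2)|\ge 2x^2,\qquad |n|\ge |3z+1|\ge 2|z|,
$$
so $|x^2-z|\le |n|$. Since $m\ne1$ we have $|m|\ge 15|n|$. Hence $z=x^2$.
\end{proof}

Let $X$ be a closed $3$-manifold. A homomorphism $\phi$ from $\pi_1(X)$ to any group has a Cheeger--Gromov invariant $\rt(X,\phi)$. A character $\theta:H_1(X)\to S^1$ of finite order has an Atiyah--Singer invariant $\rho(X,\theta)$. Both are additive over components. If the coefficient system extends over a topological $4$-manifold bounded by $X$, then the invariant is the $L^2$-signature (respectively the twisted signature) of that manifold minus its ordinary signature \cite[\S2]{Ch3}, \cite{CG}, \cite[\S14B]{Wa}. Cha proved \cite[\S1.2]{Ch3} that if $X$ has a triangulation with $n$ tetrahedra then, for every $\phi$,
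\begin{equation}\label{eq:cha}
|\rt(X,\phi)|\le \kappa n,\qquad \kappa=363090 .
\end{equation}
If $\theta^k=1$ then $\rt(X,\theta)$ is the average of $\rho(X,\theta^j)$ over $j\in\Z_k$. So, for $k$ even,
\begin{equation}\label{eq:avg}
\Bigl|\,\underset{j\text{ odd}}{\operatorname{average}}\ \rho(X,\theta^j)\Bigr|
=\bigl|2\rt(X,\theta)-\rt(X,\theta^2)\bigr|\le 3\kappa n .
\end{equation}

To \textbf{infect} $X$ along a framed knot $\gamma$ by a knot $J\subset S^3$ is to replace a tubular neighborhood $\nu\gamma$ by the exterior $E(J)$. The meridian of $J$ is glued to the longitude of $\gamma$, which we continue to call $\gamma$, and the longitude of $J$ is glued to the meridian of $\gamma$. The result $X^*$ has a degree one map to $X$. This map is an isomorphism on homology, and on $\pi_1$ it is the quotient by the normal closure of the commutator subgroup of $\pi_1(E(J))$. Let $J_N$ be the connected sum of $N$ copies of a trefoil, whose handedness is chosen to give the signs below.

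\begin{lem}\label{lem:sign}
Let $X^*$ be obtained by infecting $X$ by $J_N$ along each of the disjoint framed knots $\gamma_1,\dots,\gamma_q$.
\begin{itemize}
\item[a)] If $\phi$ maps $\pi_1(X)$ to a torsion-free group then
$$\rt(X^*,\phi)-\rt(X,\phi)=\tfrac43N\cdot\#\{j:\phi(\gamma_j)\neq1\}.$$
\item[b)] If $\theta$ is a character of $2$-power order then $H_1(X^*;\theta)\cong H_1(X;\theta)$ and
$$\rho(X^*,\theta)-\rho(X,\theta)\ge 2N\cdot\#\{j:\theta(\gamma_j)=-1\}.$$
\end{itemize}
\end{lem}

\begin{proof}
Infection by $J_N$ is infection by the trefoil along $N$ parallel curves. The trefoil exterior is obtained from a solid torus by surgery on a null-homotopic curve, whose equivariant self-linking is the Alexander polynomial \cite[\S7C]{Ro}. So there is a cobordism $U$ from $X$ to $X^*$ that is homotopy equivalent to $X$ with $qN$ two-spheres wedged on. Its equivariant intersection form vanishes on classes from $X$. On the spheres it is diagonal, with $N$ entries $1-\gamma_j-\gamma_j^{-1}$ for each $j$.

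Each entry contributes $-1$ to the ordinary signature. At $z\in S^1$ it therefore contributes $\operatorname{sign}(1-z-\bar z)+1$ to the signature defect. This is nonnegative, is $0$ at $z=1$, is $2$ at $z=-1$, and has mean $4/3$. The two formulas follow. Finally $1-z-\bar z\neq0$ if $z$ has $2$-power order, so $H_2(U;\theta)\to H_2(U,X^*;\theta)$ is onto. Hence $H_1(X^*;\theta)\cong H_1(U;\theta)\cong H_1(X;\theta)$.
\end{proof}

The next lemma is a version of the main theorem of \cite{CFT}. It rests on Freedman's theorem that any untwisted Whitehead double of a boundary link bounds disjoint locally flat disks in $B^4$, such that the fundamental group of their complement is freely generated by meridians \cite{Fr}; see also \cite[Theorem A]{CKP}.

\begin{lem}\label{lem:null}
Let $X$ be a boundary component of a connected $4$-manifold $V$ with $H_*(V,X;\Q)=0$. Let $\gamma\subset X$ be a knot that is null-homotopic in $V$. Then $\gamma$ has a framing with rational self-linking number zero. If $X^*$ is obtained by infection along $\gamma$ with this framing, by any knot $J$, then there is a $4$-manifold $V^*$ with boundary $(\partial V-X)\sqcup X^*$ and a map $V^*\to V$ that extends the evident map of boundaries and is an isomorphism on $\pi_1$ and on integral homology.
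\end{lem}

\begin{proof}
Since $V$ is smoothable away from a point \cite[\S8.2]{FQ}, $\gamma$ bounds a generically immersed disk, say with $c\geq1$ double points. A neighborhood of the disk is a kinky handle $H\cong\natural^c S^1\times B^3$ with $H\cap X=\nu\gamma$. Its standard framing is the one for which the disk has algebraic self-intersection zero. Since $H_*(V,X;\Q)=0$, the class of $\gamma$ in $H_1(X)$ is torsion, and this is the framing with self-linking zero.

In the usual diagram of a kinky handle \cite[\S6.1]{GS}, $\gamma$ is a zero-framed unknot and $\partial H$ is zero surgery on the untwisted Whitehead doubles of $c$ parallel meridians of $\gamma$. Infection turns $\partial H$ into zero surgery on a Whitehead double of $c$ untwisted parallel copies of $J$. These copies form a boundary link. Let $H^*$ be the exterior of the disks given by Freedman's theorem. It has the homology of a wedge of $c$ circles.

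The group $\pi_1(\partial H^*)$ maps onto each of the free groups $\pi_1(H^*)$ and $\pi_1(H)$, by maps that are isomorphisms on $H_1$. By Stallings' theorem \cite{St}, both kernels equal the intersection of the lower central series. Since $H$ is aspherical, $\partial H^*\to\partial H$ therefore extends to a map $H^*\to H$ that is an isomorphism on $\pi_1$, and hence on homology. Form $V^*$ by replacing $H$ with $H^*$, glued along $\partial H-\nu\gamma$, and apply the theorems of van Kampen and Mayer--Vietoris.
\end{proof}

\section{Blocks and Duality for the Rational Derived Series}\label{sec:blocks}

We first describe the pieces from which $M_f$ is built. We then find what each piece forces on an arbitrary rational homology cobordism.

\begin{defn}
A \textbf{block} is a smooth $4$-manifold $Z$ with connected boundary, together with a framed knot $\ell\subset\partial Z$ such that $\ell\to Z$ is a $\Zh$-homology equivalence. Put $Q=\partial Z-\nu\ell$. To \textbf{attach} the block to a closed $3$-manifold $X$ along a framed knot $\eta$ is to form
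$$
X^+=(X-\nu\eta)\cup Q ,
$$
matching longitudes and matching meridians. We call the common meridian $\mu$.
\end{defn}

By duality, $H_1(Q;\Q)\cong\Q$ is generated by the longitude, and $\mu$ is zero in it. The quotient of $\pi_1(X^+)$ by the normal closure of $\mu$ is the pushout
$$
\pi_1(X)*_{\eta=\ell}\pi_1(\partial Z).
$$
If $X$ is a boundary component of $V$, then $X^+$ is a boundary component of $V^+=V\cup_{\nu\eta=\nu\ell}Z$, and $V\to V^+$ is a $\Zh$-homology equivalence. We use three blocks.

\smallskip
\textbf{The Klein block.} Let $P$ be the orientable $I$-bundle over the Klein bottle, and $Z=P\times[-1,1]$. Write $P_\pm=P\times\{\pm1\}$. Then
$$
\pi_1(\partial Z)=\langle r,s,g\mid r^2=s^2,\ rgr^{-1}=sgs^{-1}=g^{-1}\rangle ,
$$
where $\pi_1(P_-)=\langle r,g\rangle$, $\pi_1(P_+)=\langle s,g\rangle$ and $\pi_1(\partial P)=\langle r^2,g\rangle$. In $\pi_1(Z)$ we have $s=r$. Let $\ell$ be the simple curve $r^2g$ on $\partial P\times\{0\}$, and put
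$$
a=g^2,\qquad w=sr^{-1}.
$$
With the convention $[x,y]=xyx^{-1}y^{-1}$ we have, since $r^2$ is central,
\begin{equation}\label{eq:copy}
[\ell^n,r]=[g^n,r]=a^n\qquad(n\in\Z).
\end{equation}
For $y\in\Z$, a Dehn twist along a boundary-parallel torus in $P_+$ fixes $r$ and $g$ and sends $s$ to $g^ysg^{-y}$. It is supported in $Q$. If we alter the identification of $X^+$ with a component of $\partial V^+$ by this twist, then $w$ maps to $a^y$ in $\pi_1(V^+)$. We then say that the block is \textbf{filled with parameter $y$}.

\smallskip
\textbf{The exponential block.} Let $Z$ be the exterior of the standard ribbon disk for the stevedore knot, and let $\ell$ be the core of the surgery solid torus in $\partial Z$. Then $Q$ is the knot exterior, and $\pi_1(Q)$ maps onto
$$
\pi_1(Z)=\langle \ell,c\mid \ell c\ell^{-1}=c^2\rangle
$$
(see \cite{FT}). We fix a preimage of $c$ in $\pi_1(Q)$ and also call it $c$.

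\smallskip
\textbf{The root block.} Let $Z=S^1\times B^3$, with $\pi_1(\partial Z)=\langle u\rangle$, and let $\ell$ be a closed $2$-braid representing $u^2$. A sphere $\{pt\}\times S^2$ meets $Q$ in an annulus with oriented boundary $2\mu$. Closing this up with an annulus in $\partial Q$, and pushing inward, gives a Klein bottle $F\subset Q$. The integral Bockstein of $[F]\in H_2(Q;\Z_2)$ is $\mu$, and $F\cdot u=1$.

\smallskip
Now let $W$ be any $\Q$-homology cobordism from $Y$ to $M$, both connected, and let $G=\pi_1(W)$. Fix an epimorphism $G\to\Z$. Put $G_0=G$, let $G_1$ be the kernel of this epimorphism, and continue with the \textbf{rational derived series} of $G_1$:
$$
G_{n+1}=\ker\bigl(G_n\to H_1(G_n;\Q)\bigr),\qquad \G_n=G/G_n,\qquad \G=G/\textstyle\bigcap_n G_n .
$$
Each $\G_n$ is poly-(torsion-free abelian). So $\G_n$ and $\G$ are torsion-free, and each nontrivial finitely generated subgroup of $\G_n$ has infinite abelianization. The ring $\Q\G_n$ has a skew field of fractions $\K_n$ \cite[\S2]{COT}. By a theorem of Strebel, a finite free $\Q\G_n$-chain complex that is acyclic over $\Q$ is acyclic over $\K_n$ \cite{Str}, \cite[Proposition 2.10]{COT}. Hence
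\begin{equation}\label{eq:acyclic}
H_*(W,Y;\K_n)=0 .
\end{equation}

Suppose $X$ is a closed connected $3$-manifold and $\phi:\pi_1(X)\to\G$ is a homomorphism. For a $2$-chain $\Sigma$ in the associated $\G_n$-cover, and a loop $\tilde\gamma$ missing its boundary and all translates thereof, put
$$
\langle\Sigma,\tilde\gamma\rangle=\sum_{h\in\G_n}(\Sigma\cdot h\tilde\gamma)\,h .
$$
This is left $\Q\G_n$-linear in $\Sigma$, so it extends to chains with coefficients in $\K_n$.

\begin{defn}\label{defn:isotropic}
The map $\phi$ is \textbf{isotropic} if the following holds for each $n\geq1$. Let $b$ and $\gamma$ be disjoint loops in $X$ that are trivial in $\G_{n+1}$, with lifts $\tilde b$ and $\tilde\gamma$ to the $\G_n$-cover. Then $\langle\Sigma,\tilde\gamma\rangle\in\Q\G_n$ for each $\K_n$-chain $\Sigma$ with $\partial\Sigma=\tilde b$.
\end{defn}

We shall use this in the following form, for $0\neq\lambda\in\Q\G_n$:
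\begin{equation}\label{eq:iso}
\partial\Sigma=\lambda\tilde b\quad\Longrightarrow\quad\langle\Sigma,\tilde\gamma\rangle\in\lambda\,\Q\G_n .
\end{equation}

\begin{lem}\label{lem:isotropic}\
\begin{itemize}
\item[a)] The map $\pi_1(M)\to\G$ is isotropic.
\item[b)] Suppose $X^+$ is obtained from $X$ by attaching a block, or by infecting, along $\eta$. If $\pi_1(X^+)\to\G$ is isotropic and kills the meridian $\mu$ of $\eta$, then the induced map $\pi_1(X)\to\G$ is isotropic.
\end{itemize}
\end{lem}

\begin{proof}
a) (Compare \cite[Theorem 4.4]{COT}.) Since $b$ and $\gamma$ lie in $G_{n+1}$, their lifts bound rational chains $C_b$ and $C_\gamma$ in the $\G_n$-cover of $W$. By \eqref{eq:acyclic} the cycle $\Sigma-C_b$ is homologous into $Y$, so it has zero intersection with $[C_\gamma]\in H_2(W,M;\K_n)$. Thus $\langle\Sigma,\tilde\gamma\rangle$ is, up to sign, the equivariant intersection number of $C_b$ and $C_\gamma$. This lies in $\Q\G_n$.

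b) Let $Q$ be the piece that replaces $\nu\eta$, and $T=\partial Q$. We claim that a $1$-cycle on $T$ with $\K_n$ coefficients that bounds in $\nu\eta$ also bounds in $Q$. If $\eta\ne1$ in $\G_n$, this holds because $H_1(T;\K_n)=0$. If $\eta=1$ in $\G_n$, then the image of $\pi_1(Q)$ in $\G_n$ has finite abelianization and so is trivial. The claim then holds because $\mu=0$ in $H_1(Q;\Q)$.

Given $b$, $\gamma$ and $\Sigma$ in $X$, we may assume that $b$ and $\gamma$ miss $\nu\eta$. Replace the part of $\Sigma$ inside $\nu\eta$ by a chain in $Q$ with the same boundary. This gives a chain in $X^+$ and does not change $\langle\Sigma,\tilde\gamma\rangle$.
\end{proof}

From now on we use the same letter for a loop and for its images in various groups.

\begin{prop}\label{prop:blocks}
Let $X^+$ be obtained from $X$ by attaching a block along $\eta$. Suppose $\pi_1(X^+)\to\G$ is isotropic and kills $\mu$.
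\begin{itemize}
\item[a)] For a Klein block: if $\eta\ne1$ in $\G_n$, then $g$ and $w$ are not both trivial in $\G_{n+1}$.
\item[b)] For a Klein block: if $\eta\neq1$ in $\G$, and $v\in\pi_1(X)$ satisfies $w=[v,r]$ in $\G$, then $v$ is a power of $\eta$ in $\G$.
\item[c)] For an exponential block: if $\eta\neq1$ in $\G$ and $\pi_1(Q)\to\G$ factors through $\pi_1(Z)$, then $c\ne1$ in $\G$.
\end{itemize}
\end{prop}

\begin{proof}
a) Suppose both are trivial. Then $\eta=s^2$, so $s$ has infinite order in $\G_n$. Cut the core Klein bottle of $P_+$ along $g$. The resulting annulus lifts to a chain $\Sigma$ with $\partial\Sigma=(1+s)\tilde g$. The element $w=sr^{-1}$ is represented by a loop that crosses this Klein bottle exactly once. So by \eqref{eq:iso}, $(1+s)\Q\G_n$ contains an element of $\G_n$. This is impossible, since $\Q\G_n$ is free over $\Q[s^{\pm1}]$ on coset representatives, and $1+s$ is not a unit of $\Q[s^{\pm1}]$.

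b) Take any $n$ with $\eta\ne1$ in $\G_n$. Cut the torus $T=\partial Q$ along $\mu$. The resulting annulus lifts to a chain $\Sigma$ with $\partial\Sigma=(\eta-1)\tilde\mu$. Put the base point just outside $Q$. Represent $v$ by a loop outside $Q$, and represent $r$ and $s$ by loops that enter and leave $Q$ once, next to the base point.

By hypothesis $vr=sv$, so $\gamma=vrv^{-1}s^{-1}$ is trivial in $\G$. Its lift enters the preimage of $Q$ through $v\Sigma$, leaves through $vr\Sigma$, enters through $s\Sigma$, and leaves through $\Sigma$. Hence $\langle\Sigma,\tilde\gamma\rangle=\pm\bar\xi$, where the bar inverts group elements and
$$
\xi=v-sv+s-1 .
$$
By \eqref{eq:iso}, $\xi\in\Q\G_n(\eta^{-1}-1)$. So $\xi$ maps to zero in the vector space with basis $\G_n/\langle\eta\rangle$. The term $-1$ must cancel, so $v\in\langle\eta\rangle$ or $s\in\langle\eta\rangle$.

If $s\in\langle\eta\rangle$ then $g=s^{-2}\eta$ commutes with $s$, so $g^2=1$ and $g=1$. Then $\eta=s^2\in\langle\eta^2\rangle$, which is absurd. Thus $v$ is a power of $\eta$ in $\G_n$ for all large $n$. The exponent does not depend on $n$, because $\eta$ has infinite order. So the same equation holds in $\G$.

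c) The rational Blanchfield form of the stevedore knot is nonzero. So there are disjoint null-homologous loops $b,\gamma$ in $Q$, a nonzero $\lambda\in\Q[\ell^{\pm1}]$, and a chain $\Sigma$ in the infinite cyclic cover of $Q$, with
$$
\partial\Sigma=\lambda\tilde b,\qquad\langle\Sigma,\tilde\gamma\rangle\notin\lambda\,\Q[\ell^{\pm1}] .
$$
If $c=1$ in $\G$, the commutator subgroup of $\pi_1(Q)$ dies in $\G$. For large $n$ the $\G_n$-cover of $Q$ is then a disjoint union of infinite cyclic covers. Since $\Q\G_n$ is free over $\Q[\ell^{\pm1}]$ on coset representatives, this contradicts \eqref{eq:iso}.
\end{proof}

\section{The Homology Cobordism Version of Hilbert's Tenth Problem}\label{sec:main}

We come now to the main results.

\begin{thm}\label{thm:main}
Let $Y$ be a closed connected $3$-manifold with $b_1(Y)>0$. There is an algorithm that assigns to each integer polynomial $f$, in any number of variables, a closed connected $3$-manifold $M_f$ with the following properties.
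\begin{itemize}
\item[a)] If $f$ has an integer zero then $M_f$ is $\Zh$-homology cobordant to $Y$.
\item[b)] If $M_f$ is $\Q$-homology cobordant to $Y$ then $f$ has an integer zero.
\end{itemize}
\end{thm}

\begin{cor}\label{cor:undecidable}
Let $R$ be $\Z_p$ with $p$ an odd prime, or $\Q$, or $\Zh$. Let $Y$ be any closed connected $3$-manifold with $b_1(Y)>0$. No algorithm decides whether a closed $3$-manifold is $R$-homology cobordant to $Y$. This remains true if the input is required to be hyperbolic.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}]
By the theorem, $M_f$ is $R$-homology cobordant to $Y$ exactly when $f$ has an integer zero. This is undecidable \cite{Mat}. Every closed $3$-manifold is PL $\Z$-homology cobordant to a hyperbolic one \cite{My}, \cite[Theorem 2.6]{Ru}. We can find such a cobordism for $M_f$ by running through all triangulated $4$-manifolds, because homology is computable, and homeomorphism and hyperbolicity of $3$-manifolds are decidable \cite{Ku}.
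\end{proof}

\begin{cor}\label{cor:invariants}
Let $R$ and $Y$ be as above. Let $I_1,I_2,\dots$ be invariants of $R$-homology cobordism such that, given $n$ and $M$, one can decide whether $I_n(M)=I_n(Y)$. Then there is a $3$-manifold $M$ that is not $R$-homology cobordant to $Y$, although $I_n(M)=I_n(Y)$ for all $n$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:invariants}]
Otherwise we could solve Hilbert's tenth problem by searching simultaneously for a zero of $f$ and for an $n$ with $I_n(M_f)\neq I_n(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:arith} we may replace $f$ by a divisibility system in $y_1,\dots,y_l$ and $e_1,\dots,e_k$. Fix $t\in\pi_1(Y)$ of infinite order in $H_1(Y)$.

\smallskip
\textbf{The construction.} Starting from $Y$, we attach blocks one after another. We also keep a finitely presented quotient $\Pi$ of the fundamental group of the current manifold, starting with $\pi_1(Y)$. To attach a block along an \emph{element} $\eta\in\Pi$ means to attach it along any based framed knot that represents $\eta$, and to replace $\Pi$ by $\Pi*_{\eta=\ell}\pi_1(\partial Z)$. To \emph{impose} a relation means to add it to $\Pi$, leaving the manifold alone.

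We further keep an element of $\Pi$ called the \textbf{unit}, and a list of elements called \textbf{registers}. A register is meant to be a power of the unit, and to store the exponent. One register is called the \textbf{guard}. There are two basic operations.

\begin{itemize}
\item $\operatorname{Test}(\eta,v)$. Attach a Klein block along $\eta$ and impose $w=[v,r]$, where $w$ and $r$ belong to this block. The unit and the registers are unchanged.
\item $\operatorname{New}$. Attach a Klein block along the unit, with elements $r,g,a,w$. Replace each register $v$ by $[v,r]$, make $a$ the unit, and add $w$ to the registers. Put $d=w^2a$, and let $z$ be the updated guard. Perform $\operatorname{Test}(a,w)$ and $\operatorname{Test}(d^2,zd^{-1})$.
\end{itemize}

\noindent The construction has six steps.

\begin{enumerate}
\item Attach a Klein block along $t$, with elements $g_0,a_0,w_0$, and perform $\operatorname{Test}(a_0,w_0)$. The unit is $a_0$. The only register is the guard $w_0^2a_0$.
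\item Perform $\operatorname{New}$ $k+1$ times. Let $v_0,\dots,v_k$ be the added registers, as they stand at the end of this step.
\item Attach an exponential block along the unit. Impose finitely many relations so that $\pi_1(\partial Z)\to\Pi$ factors through $\pi_1(Z)$. Perform $\operatorname{Test}(c,v_icv_i^{-1})$ for $0\le i\le k$. Make $c$ the unit, and discard the old registers. The new guard is $[v_0,c]$. The other new registers are $v_icv_i^{-1}$ and $v_i^2cv_i^{-2}$ for $1\le i\le k$; they stand for $2^{e_i}$ and $4^{e_i}$.
\item Perform $\operatorname{New}$ $l$ times. The added registers stand for $y_1,\dots,y_l$.
\item For a form $L$, let $\widehat L$ be the corresponding product of powers of the unit and the registers, in any order. For each condition $L=0$ impose $\widehat L=1$. For each condition $L\mid L'$ perform $\operatorname{Test}(\widehat L,\widehat{L'})$.
\item Attach a root block along $a_0$, and impose $[w_0,u]=1$.
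\end{enumerate}

Call the resulting manifold $M_0$. The kernel of $\pi_1(M_0)\to\Pi$ is normally generated by the meridians of the blocks and by loops that represent the imposed relations. Realize these by disjoint knots $\gamma_1,\dots,\gamma_q$. For the last relation, we use a loop $w_0$ outside the piece $Q$ of the root block, and a loop $u$ that crosses its Klein bottle $F$ once. Give $\gamma_j$ the framing with rational self-linking zero if there is one, and any framing otherwise. Let $n_0$ be the total number of tetrahedra in triangulations of $M_0$ and $Y$, and put
$$
N=10^8n_0 .
$$
Define $M=M_f$ by infecting $M_0$ by $J_N$ along every $\gamma_j$. All of these steps are effective.

\smallskip
\textbf{Proof of a).} Take a solution of the system. Choose $e_0\ge1$ so that each $2y_j+1$ divides $2^{e_0}-1$, and define $x_0$ by
$$
2x_0+1=\prod_{i=0}^k(2e_i+1).
$$
Glue the blocks in order to $Y\times[0,1]$, to obtain a $\Zh$-homology cobordism $V$ from $Y$ to $M_0$. We choose the parameters so that, at each stage, the map from the fundamental group of the $3$-manifold to that of the cobordism factors through $\Pi$, and each register maps to a power of the unit.

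Fill the first Klein block with parameter $x_0$. Fill the first block of each operation $\operatorname{New}$ with parameter $e_0,\dots,e_k,y_1,\dots,y_l$ in turn. By \eqref{eq:copy}, $\operatorname{New}$ preserves the exponents stored in the old registers, and the added register stores the parameter. So the guard stores $2x_0+1$ in step (2). In step (3), the relation $\ell c\ell^{-1}=c^2$ shows that the new registers store $2^{e_i}$ and $4^{e_i}$, and that the new guard stores $2^{e_0}-1$.

In each $\operatorname{Test}(\eta,v)$ we have $v=\eta^y$ in the cobordism, for some $y$. For the second test in $\operatorname{New}$, this is because the guard stores an odd multiple of the exponent of $d$. In step (5) it is because we started with a solution. For the other tests it is clear. Fill the block of the test with parameter $y$. Then $w=a^y=[v,r]$ by \eqref{eq:copy}, as required. The remaining relations of steps (3) and (5) hold by construction, and that of step (6) holds because $w_0=u^{2x_0}$.

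Thus every $\gamma_j$ is null-homotopic in $V$. Apply Lemma~\ref{lem:null} to them one at a time. At each stage the remaining curves stay null-homotopic and keep their self-linking numbers. The result is a $\Zh$-homology cobordism from $Y$ to $M$.

\smallskip
\textbf{Proof of b).} Let $W$ be a $\Q$-homology cobordism from $Y$ to $M$. The cobordism $V$ exists for any choice of parameters, and shows that $t$ has infinite order in $H_1(M_0)\cong H_1(M)$. So we can choose an epimorphism $\pi_1(W)\to\Z$ that does not kill the loop $t$ in $M$. We use the notation of Section~\ref{sec:blocks}.

We claim that each $\gamma_j$ dies in $\G$. If not, take the largest $n\geq0$ such that they all lie in $G_n$. A knot group is normally generated by a meridian, so the group of each copy of $E(J_N)$ maps into $G_n$. Hence $\pi_1(M)\to\G_{n+1}$ factors through $\pi_1(M_0)$, and some $\gamma_j$ survives. The ordinary signature of $W$ is zero, and by \eqref{eq:acyclic} so is its $L^2$-signature over $\G_{n+1}$. So $M$ and $Y$ have the same invariant $\rt$ over $\G_{n+1}$. Then Lemma~\ref{lem:sign}a) and \eqref{eq:cha} give $4N/3\le\kappa n_0$, which is false.

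Therefore $\pi_1(M)\to\G$ factors through $\Pi$. By repeated use of Lemma~\ref{lem:isotropic}, the induced map is isotropic for $M_0$ and for each earlier manifold in the construction. So Proposition~\ref{prop:blocks} applies to each block at the moment it is attached. In particular,
\begin{equation}\label{eq:test}
\text{if $\operatorname{Test}(\eta,v)$ was performed and $\eta\ne1$ in $\G$, then $v\in\langle\eta\rangle$ in $\G$.}
\end{equation}
To get started we need the following, whose proof is postponed.

\begin{prop}\label{prop:survive}
The element $g_0$ is nontrivial in $\G$.
\end{prop}

We now work in $\G$, and show by induction that the unit is always nontrivial and each register is a power of it. After step (1) this follows from Proposition~\ref{prop:survive} and \eqref{eq:test}.

Suppose it holds before an operation $\operatorname{New}$. By \eqref{eq:copy} the old registers become powers of $a$, with the same exponents. If $a=1$ then $g=1$, so $w\neq1$ by Proposition~\ref{prop:blocks}a). In that case $z=1$ and $d=w^2$, so the second test gives $w^{-2}\in\langle w^4\rangle$. This is impossible in a torsion-free group. Hence $a\neq1$, and the first test shows that $w$ is a power of $a$.

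So after step (2) we have $v_i=\eta^{e_i}$ for some integers $e_i$, where $\eta\neq1$ is the unit. In step (3), $c\ne1$ by Proposition~\ref{prop:blocks}c). The tests give $\eta^{e_i}c\eta^{-e_i}=c^{m}$ for some $m$. If $e_i<0$, conjugating by $\eta^{-e_i}$ gives $1=2^{-e_i}m$, which is impossible. So $e_i\ge0$, the new registers store $2^{e_i}$ and $4^{e_i}$, and the guard stores $2^{e_0}-1$.

Step (4) now provides integers $y_1,\dots,y_l$. Each $\widehat L$ is the unit raised to the value of $L$, and the unit has infinite order. So the conditions $L=0$ hold. The divisors never vanish, so by \eqref{eq:test} the conditions $L\mid L'$ hold too. We have solved the system. This completes the proof of Theorem~\ref{thm:main}, modulo Proposition~\ref{prop:survive}.
\end{proof}

The usual bounds for homology twisted by a character of $2$-power order involve homology with $\Z_2$ coefficients, over which we have no control. The next lemma shows that, for a suitable choice of character, rational homology suffices.

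\begin{lem}\label{lem:det}
Let $X$ be a finite connected complex and $X_0$ a nonempty subcomplex. For each character $\theta$ of $H_1(X)$ of $2$-power order there is another such character $\theta'$, agreeing with $\theta$ on $H_1(X_0)$, such that
$$
\dim H_1(X,X_0;\theta')\le\dim H_1(X,X_0;\Q).
$$
\end{lem}

We prove it after using it.

\begin{proof}[Proof of Proposition~\ref{prop:survive}]
Suppose $g_0=1$ in $\G$. Since $t\ne1$ in $\G_1$, Proposition~\ref{prop:blocks}a) gives $w_0\ne1$ in $\G_2$. The relation $r^2=s^2$ shows that $w_0\in G_1$. Also $u^2=a_0=1$, so $u=1$, and the whole group of the piece $Q$ of the root block dies in $\G$.

\smallskip
\textbf{A finite cover.} The group $A=H_1(G_1;\Z)$ is a finitely generated module over $\Z[\G_1]=\Z[\tau^{\pm1}]$, and $w_0$ has infinite order in it. By Smith normal form over $\Q[\tau^{\pm1}]$, there is an integer $m\geq 1$ such that $A[1/m]$ is free over $\Z[1/m]$. So we can choose a prime $p\nmid m$ with $w_0\notin pA$ and $H_*(W,M;\Z_p)=0$. As $A/pA$ is finitely generated over $\Z_p[\tau^{\pm1}]$, it has a finite quotient module $A_0$ in which $w_0\neq0$. The torsion subgroup of $A$ dies in $A_0$. So, if $n$ is a multiple of the order of $\tau$ on $A_0$, we obtain epimorphisms
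$$
G\to\G_2\to A_0\rtimes\Z\to\Delta=A_0\rtimes\Z_n ,
$$
and $w_0\neq1$ in $\Delta$. Let $D=|\Delta|$, and let $W',M',Y',M_0'$ be the $\Delta$-covers of $W,M,Y,M_0$.

The module $H_*(W,M;\Z_p[\tau^{\pm1}])$ is finitely generated and $\tau-1$ acts invertibly on it, so it has finite dimension over $\Z_p$. The $A_0$-module $\Z_p[A_0]$ has a filtration with trivial quotients, so the $(A_0\rtimes\Z)$-cover of $(W,M)$ also has finite-dimensional $\Z_p$-homology. By the Wang sequence there is a constant $B$, independent of $n$, such that
$$
\dim H_*(W',M';\Q)\le\dim H_*(W',M';\Z_p)\le B .
$$
By duality, $\dim H_*(W',Y';\Q)\le B$ as well. Fix $n$ so that $D\ge100B$.

Each $\gamma_j$ has $D$ closed lifts, and $M'$ is obtained by infecting $M_0'$ by $J_N$ along all of them. We identify the homology of $M'$ with that of $M_0'$. Let $\Xi$ be the group of characters of $H_1(W')$ of $2$-power order.

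\smallskip
\textbf{Claim.} \emph{Each $\theta\in\Xi$ takes the value $-1$ on fewer than $D/100$ of the lifts of the $\gamma_j$.}

\smallskip
Put $h_i=\dim H_i(W',M';\theta)$. The claim concerns only the restriction of $\theta$ to $M'$, so by Lemma~\ref{lem:det} we may assume $h_1\le B$. The dual cell structure of $M_0'$ has at most $2n_0D$ edges, so $\dim H_1(M';\theta)\le 2n_0D$ by Lemma~\ref{lem:sign}b). By duality and the exact sequences of the two pairs,
$$
h_3=\dim H_1(W',Y';\theta)\le\dim H_1(W';\theta)+D\le 2n_0D+B+D .
$$
The pair $(W',M')$ has Euler characteristic zero, so $h_2\le h_1+h_3$. The twisted and ordinary signatures of $W'$ are at most $h_2$ and $B$ in absolute value. The numbers $h_i$ are the same for the Galois conjugates $\theta^j$, $j$ odd. Hence, for each odd $j$,
$$
|\rho(M',\theta^j)-\rho(Y',\theta^j)|\le 2n_0D+3B+D\le 4n_0D .
$$
Suppose $\theta$ takes the value $-1$ on $\sigma$ lifts. Then so does each such $\theta^j$, and Lemma~\ref{lem:sign}b) gives
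$$
2N\sigma\le 4n_0D+\rho(Y',\theta^j)-\rho(M_0',\theta^j).
$$
Average over odd $j$ and apply \eqref{eq:avg}. We get $2N\sigma\le(4+3\kappa)n_0D<2\cdot10^6n_0D$. This proves the claim.

\smallskip
\textbf{A character that violates the claim.} The piece $Q$ of the root block lifts to $D$ disjoint copies in $M_0'$, indexed by $\delta\in\Delta$. They have meridians $\mu_\delta$ and Klein bottles $F_\delta$. Since $2\mu_\delta=0$, the images of the $\mu_\delta$ span an elementary abelian $2$-group in $H_1(W')$. A random character of this subgroup is $-1$ on each nonzero element with probability $1/2$, and every character of it extends to an element of $\Xi$. The $\mu_\delta$ are lifts of one of the $\gamma_j$. So by the claim, fewer than $D/50$ of them are nonzero in $H_1(W')$.

Let $S\subset\Z_2^\Delta$ consist of the functions supported on those $\delta$ for which $\mu_\delta=0$ in $H_1(W')$. For $x\in S$ put
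$$
F_x=\sum_\delta x(\delta)[F_\delta]\in H_2(M';\Z_2).
$$
The image of $F_x$ in $H_2(W';\Z_2)$ has zero Bockstein, so it lies in $H_2(W';\Z)\otimes\Z_2$. Let $\Lambda$ be the quotient of $H_2(W';\Z)$ by the classes that have a nonzero multiple coming from $Y'$. It is free abelian of rank at most $B$. The intersection pairing of $H_2(W';\Z)$ with $H_2(W',M';\Z)$ factors through $\Lambda$. Let $S_0$ be the kernel of $S\to\Lambda\otimes\Z_2$. Then
$$
\dim S_0\ge D-D/50-B\ge 0.97D .
$$

Take $x\in S_0$. If $\alpha\in H_1(M')$ dies in $H_1(W')$, then $\alpha=\partial C$ with $C\in H_2(W',M';\Z)$, and $F_x\cdot\alpha=F_x\cdot C=0$ modulo $2$. So the character $\alpha\mapsto(-1)^{F_x\cdot\alpha}$ of $H_1(M')$ is the restriction of an element of $\Xi$. On the lift of $[w_0,u]$ that starts at $\delta$, its value is
$$
(-1)^{x(\delta)+x(\delta w_0)} .
$$
Since $w_0\ne1$ in $\Delta$, the linear map $x\mapsto\bigl(x(\delta)+x(\delta w_0)\bigr)_{\delta\in\Delta}$ has kernel of dimension at most $D/2$. So the image of $S_0$ has dimension at least $0.47D$. A subspace of $\Z_2^\Delta$ of dimension $i$ projects onto some $i$ coordinates, and so contains a vector with at least $i$ nonzero entries. Thus some element of $\Xi$ is $-1$ on at least $0.47D$ lifts of $[w_0,u]$, which is one of the $\gamma_j$. This contradicts the claim.
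\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:det}]
Let $\beta=\dim H_1(X,X_0;\Q)$. Choose $\beta$ paths with ends in $X_0$ that form a basis of this space. Attach them to $X_0$ as new $1$-cells, to form a complex $X_1$, and replace $X$ by the mapping cylinder of $X_1\to X$. Then $H_1(X,X_1;\Z)$ is finite and $X_1$ is connected. Since $H_1(X_1,X_0;\theta')$ has dimension $\beta$, it suffices to arrange that $H_1(X,X_1;\theta')=0$.

Present $\pi_1(X)$ as a quotient of the free product of $\pi_1(X_1)$ with a free group on $x_1,\dots,x_k$. Then $H_1(X,X_1;\Z)$ is the quotient of $\Z^k$ by the lattice of exponent vectors of relators. Choose relators $R_1,\dots,R_k$ whose exponent vectors form a basis of this lattice. Using Fox derivatives, put
$$
\omega=\det(\partial R_i/\partial x_j)\in\Z[H_1(X)] .
$$
This is a maximal minor of a presentation matrix of the twisted relative first homology. So $H_1(X,X_1;\theta')=0$ whenever $\theta'(\omega)\neq0$.

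Let $H$ be the largest $2$-group quotient of $H_1(X,X_1;\Z)$, and write the order of the latter as $m|H|$, with $m$ odd. Regard the characters $\psi$ of $H$ as characters of $H_1(X)$ that are trivial on $H_1(X_1)$. The fundamental formula of the Fox calculus gives
$$
\sum_j\psi(\partial R_i/\partial x_j)\,(\psi(x_j)-1)=0 ,
$$
so $\psi(\omega)=0$ if $\psi\neq1$. For $\psi=1$ we have $\psi(\omega)=\pm m|H|$.

Let $\omega_0$ be the part of $\omega$ supported on the kernel of $H_1(X)\to H$. For any character $\chi$ of $H_1(X)$,
$$
\sum_\psi(\chi\psi)(\omega)=|H|\,\chi(\omega_0).
$$
Taking $\chi=1$, we see that the coefficients of $\omega_0$ have odd sum $\pm m$. Now $\theta$ takes values in $\Z[\zeta]$ for a root of unity $\zeta$ of $2$-power order, and there is a ring map $\Z[\zeta]\to\Z_2$ that sends $\zeta$ to $1$. It sends $\theta(\omega_0)$ to $1$, so $\theta(\omega_0)\ne0$. Taking $\chi=\theta$, we find $\psi$ with $(\theta\psi)(\omega)\neq0$. Put $\theta'=\theta\psi$.

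This finishes the proof of the lemma, and with it the proofs of Proposition~\ref{prop:survive} and Theorem~\ref{thm:main}.
\end{proof}

\section{Topological Applications}\label{sec:appl}

Homology cobordism is tied to knot concordance through zero surgery, and our results pass to knots in the same way.

\begin{defn}
A knot $K$ in an $R$-homology $3$-sphere $\Sigma$ is \textbf{$R$-slice} if $\Sigma$ bounds a topological $R$-homology $4$-ball in which $K$ bounds a locally flat disk.
\end{defn}

For $R=\Q$ this says that $(\Sigma,K)$ is the identity of the rational concordance group studied by Cha \cite{Ch1}, taken in the topological category. So the next result says that equality in this group is undecidable. It makes no assertion about knots in $S^3$.

\begin{prop}\label{prop:knots}
Let $R$ be $\Z_p$ with $p$ an odd prime, or $\Q$, or $\Zh$. No algorithm decides whether a knot in a $\Zh$-homology $3$-sphere is $R$-slice.
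\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:main} to $Y=S^1\times S^2$, with $t$ a generator of $\pi_1(Y)$. Then $t$ generates $H_1(M_f;\Zh)\cong\Zh$. So integral surgery on a knot representing $t$ turns $M_f$ into a $\Zh$-homology sphere $\Sigma_f$. Let $K_f$ be the dual knot.

Suppose $f$ has an integer zero. Cap the cobordism of Theorem~\ref{thm:main}a) with $S^1\times B^3$, and attach the $2$-handle of the surgery. This gives a $\Zh$-homology ball bounded by $\Sigma_f$, in which $K_f$ bounds the cocore of the handle.

Conversely, suppose $K_f$ is $\Q$-slice. The disk has a normal bundle \cite[\S9.3]{FQ}, and its exterior has the rational homology of a circle. The boundary of this exterior is a Dehn filling of $\Sigma_f-\nu K_f$ with positive first Betti number. There is only one such filling, namely $M_f$. Removing a neighborhood of an interior circle parallel to a meridian of $K_f$ leaves a $\Q$-homology cobordism from $S^1\times S^2$ to $M_f$. So $f$ has an integer zero.

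Thus $K_f$ is $R$-slice if and only if $f$ has an integer zero, and the proposition follows.
\end{proof}

\end{document}
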